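\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb,hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Birational models with one singular point]
{Alterations, Inseparable Descent \\ and Birational Models with One Singular Point \\ in Positive Characteristic}
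\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every variety over an algebraically closed field of characteristic $p>0$ is birational to a normal projective variety with at most one singular point. There is no restriction on the dimension or on $p$. The proof has two parts. We construct Galois alterations whose ramification can be contracted to a finite set, and we show that projective models with isolated singularities descend through purely inseparable extensions. As a consequence, the condition $(\mathbf{RS2})$ of Ghorpade and Lachaud holds for every variety over a finite field, after a finite extension of that field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We prove three results in this paper. The principal one is that, up to birational equivalence, the singularities of any variety can be confined to a single point.

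\begin{main}
Let $X$ be a projective variety over an algebraically closed field of characteristic $p>0$. There are a normal projective variety $Y$ and a point $y\in Y$ such that $Y\setminus\{y\}$ is smooth and admits a birational morphism to $X$.
\end{main}

Thus every function field of dimension $n$ has a projective model which is regular in codimension $n-1$. The problem of finding a smooth projective model is reduced to the case of one isolated singularity. We do not resolve that last singularity. Nor do we claim that the map to $X$ is defined at $y$, or that it is an isomorphism above the smooth locus of $X$. The Main Theorem is proved in section~\ref{OnePoint}, by combining the other two results.

The second result concerns wild ramification (Theorem~\ref{Alt}). Every finite extension of a function field $K$ lies in a finite normal extension $L$ which has a projective model with the following property: outside a finite set, the model is locally toric and $\Aut(L/K)$ acts freely on it. This is proved in sections~\ref{Covering} and~\ref{Galois}.

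The third result concerns inseparability (Theorem~\ref{Descent}). If a finite purely inseparable extension of $K$ has a projective model with isolated singularities, then so does $K$. This is proved in section~\ref{Insep}, which is independent of the earlier sections. Consequences over finite fields are given in section~\ref{Finite}.

We now describe the background. Resolution of singularities is due to Hironaka \cite{Hir} in characteristic $0$. In characteristic $p$ it is known in dimension at most $3$, by Abhyankar \cite{Abh} and Cossart and Piltant \cite{CP}. Perry and Schreieder \cite{PS} have recently sketched a proof for $p$ large compared with the dimension. Proofs of the general case have been announced in the preprints \cite{Hu} and \cite{Tian}; we have not verified them and do not use them.

For arbitrary $n$ and $p$, the established substitutes either enlarge the function field, as in the theorems of de Jong \cite{dJ} and Temkin \cite{Tem}, or weaken regularity, as in Macaulayfication \cite{Kaw}. Even regularity in codimension $2$ is delicate. One can resolve $X$ above its points of codimension $2$ (see \cite{Hau}), but new singularities of codimension $2$ may then appear above points of higher codimension. In their work on the Lang--Weil conjecture, Ghorpade and Lachaud \cite[Sec.~10]{GL} therefore introduced, as a hypothesis called $(\mathbf{RS2})$, the existence of a normal projective model regular in codimension $2$. That hypothesis was the starting point of this paper.

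The equivariant theorem of de Jong \cite[Thm.~7.3]{dJ} leaves two obstacles between an alteration and a birational model: a quotient by a finite group, possibly wild, and a purely inseparable extension. We remove each of them outside a finite set. The induction of section~\ref{Galois} follows de Jong in using families of stable curves, with toroidal geometry as in \cite{AdJ} and \cite{BP}. What we add is a divisor that is large enough to contract the fixed points. Proposition~\ref{Split} rests on Krasner's argument and resembles the local splitting theorems of Rumely and Moret-Bailly \cite{MB}. The modifications $ew=h$ used throughout are dilatations, as in N\'eron's smoothening \cite{BLR}. The use of $p$-th powers as coefficients that differentiation does not see is familiar from \cite{Poo}. For the singularities of $p$-closed foliations in dimensions $2$ and $3$, see \cite{Pos}.

\section{Cones and Toroidal Divisors}
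\label{Prelim}

Until section~\ref{Finite}, the ground field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral, and points are closed points. A \emph{model} of a function field $K$ is a projective variety with function field $K$. A \emph{$G$-model} is one to which the action of a finite group $G$ extends. One model \emph{dominates} another if the rational map between them is a morphism. An \emph{almost smooth model} is a pair $(Y,U)$, where $Y$ is a model and $U\subset Y$ is a smooth open set with finite complement. If $L/K$ is finite and normal with group $G=\Aut(L/K)$, then $L^G/K$ is purely inseparable.

Unless we say otherwise, a \emph{blow-up} is the normalized blow-up of a nonzero coherent fractional ideal. Divisors keep their names when pulled back, and $|D|$ is the support of $D$. In local arguments we treat sections of line bundles as functions.

Let $M$ be an ample line bundle on a projective variety $X$, and let $R=\bigoplus_j H^0(X,M^j)$. The cone $\Proj R[w]$, with $\deg w=1$, is the union of the total space of $M$ and one point, the \emph{vertex}. It is obtained from the $\PP^1$-bundle compactifying $M$ by contracting the section at infinity. If $s$ is a rational section of $M$, we write $X_s$ for the closure of its graph in the cone. This is a model of $k(X)$.

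Let $S$ be a normal variety. We call an effective Cartier divisor $D$ on $S$ \emph{toroidal} if $S$ is covered by \'etale charts $S\leftarrow S_\alpha\to T$, with $T$ a normal toric variety, in which $|D|$ is the inverse image of a union of invariant prime divisors. We do not require all the invariant divisors to occur, so an effective Cartier divisor with smaller support is again toroidal. If $0$ is toroidal, we say that $S$ is \emph{locally toric}.

A \emph{boundary divisor} is a Cartier divisor supported in $|D|$. A \emph{monomial} is a rational function whose divisor is a boundary divisor. A \emph{monomial ideal} is a fractional ideal generated locally by monomials.

\begin{lemma}
\label{Tor}
Let $D$ be a toroidal divisor on $S$.
\begin{enumerate}
\item $D$ remains toroidal on the blow-up of a monomial ideal.
\item Let $S'\to S$ be a family of connected nodal curves, smooth outside $|D|$, and let $Z$ be a sum of disjoint sections lying in the smooth locus. Then $D+Z$ is toroidal on $S'$.
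\item Let $\psi:S\to\PP^N$ be a morphism which is unramified outside the inverse image of a finite set, and let $H$ be the pullback of a general hyperplane. Then $D+H$ is toroidal.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, a monomial is locally a unit times a character. This gives (i). In (ii), the family is \'etale locally $S\times\Aff^1$, or $\{uv=\chi\}\subset S\times\Aff^2$ with $\chi$ a monomial. Both have toric charts of the required kind.

For (iii), fix finitely many charts. The divisor $H$ avoids the inverse image of the finite set. By Bertini's Theorem \cite[Cor.~6.11]{Jou}, it is transversal to the inverse image of each torus orbit $O$. Near $O$ we have $T=T'\times O$, and the invariant divisors come from $T'$. Let $h$ be a local equation of $H$. Then the morphism of smooth $T'$-schemes
\begin{equation}
\label{Product}
(\mathrm{pr},h):S_\alpha\longrightarrow T'\times\Aff^1
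\end{equation}
is smooth at the points of $H$ above $O$, because it is smooth on the fibre. This proves (iii).
\end{proof}

\begin{remarks}
\label{Rem}
We use the following facts without further mention.

(i) Suppose that $S$ is projective and that $|D|$ is the support of an ample effective divisor. This remains true after blowing up a fractional ideal which is trivial outside $|D|$.

(ii) Let $P$ and $P'$ be boundary divisors. After blowing up $\OO(-P)+\OO(-P')$ they become \emph{comparable}: near each point, $P\le P'$ or $P'\le P$.

(iii) If a finite group acts on $(S,D)$, a monomial blow-up can be made equivariant by replacing the ideal with the product of its conjugates.
\end{remarks}

\begin{proposition}
\label{ToricToSmooth}
Let $W$ be a projective variety which is locally toric outside a finite set $W_0$. Then $k(W)$ has an almost smooth model $(Y,U)$ with a birational morphism $U\to W\setminus W_0$.
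\end{proposition}

\begin{proof}
By a theorem of W{\l}odarczyk \cite[Thm.~7.17.1]{Wlo}, \'etale locally toric varieties over any field have a canonical projective resolution which commutes with smooth morphisms. Write this resolution of $W\setminus W_0$ as the blow-up of an ideal. Extend the ideal to $W$ so that it vanishes on $W_0$, and let $\pi:\widetilde W\to W$ be its blow-up. We obtain an effective Cartier divisor $E\supset\pi^{-1}(W_0)$ with $-E$ relatively ample.

Choose a very ample $\LL$ on $W$ such that $M=\pi^*\LL(-pE)$ is ample. Let $e$ be the equation of $pE$, and let $h$ be a general section of $\LL$. Then $h$ vanishes at no point of $W_0$ and on no component of $E$. In the chart \eqref{Product} the resolution is pulled back from that of $T'$, so $\{h=0\}$ is smooth in $\widetilde W$.

Consider the hypersurface $ew=h$ in the total space of $M$. It has no point above $W_0$. Since $de=0$, we have $d(ew-h)=e\,dw-dh$, so the hypersurface is smooth. None of its components lies in $\{e=0\}$. It is therefore the complement of the vertex in $Y=\widetilde W_{h/e}$.
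\end{proof}

\section{Contracting the Ramification of a Covering}
\label{Covering}

We first contract the fixed points of a given Galois group, with no control on the singularities.

\begin{proposition}
\label{Split}
Let $X$ be a model of $K$ of dimension $n\ge1$, let $F\subset X$ be finite, and let $L_0/K$ be a finite Galois extension with group $\Gamma$. There are a model $X_1$ of $K$, a point $o\in X_1$, and a $\Gamma$-model $Y$ of $L_0$ dominating $X$ and $X_1$, with the following property. Every point of $Y$ which lies above $F$, or has a nontrivial stabilizer, lies above $o$.
\end{proposition}

\begin{proof}
We may assume that $X$ is normal. Let $Y_0$ be its normalization in $L_0$. Choose a very ample $\LL$ on $X$ and a section $\alpha\in H^0(Y_0,\LL)$ with $|\Gamma|$ distinct conjugates. Choose $b\ge1$ and a nonzero $e\in H^0(X,\LL^b)$ which vanishes on $F$ and is divisible by $\prod_{\sigma\ne\tau}(\sigma\alpha-\tau\alpha)$.

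Put $c=2n|\Gamma|$, and take $d$ with $d|\Gamma|>bc$. For general $\beta_1,\dots,\beta_d\in H^0(X,\LL)$, set
$$
h_\nu=\prod_{\sigma\in\Gamma}(\beta_\nu+\sigma\alpha),\qquad h=h_1\cdots h_d .
$$
These are sections on $X$. A general $h_\nu$ does not vanish on a given finite set. Choosing the $\beta_\nu$ in succession, we may thus assume that $h$ has no zero on $F$, and that at most $n$ of the $h_\nu$ vanish at any point. Hence at most $c/2$ of the factors $\beta_\nu+\sigma\alpha$ vanish at any point of $Y_0$.

The quotient $h/e^c$ is a rational section of an ample line bundle. Let $X_1=X_{h/e^c}$ and let $o$ be its vertex. Let $Y$ be the blow-up of $Y_0$ in the product of $(h,e^c)$ and all the ideals $(\beta_\nu+\sigma\alpha,\,e^2)$. This is a $\Gamma$-model, and it dominates $X_1$.

Let $y\in Y$ be a point not above $o$, so that $h/e^c$ is regular at $y$. If $e(y)\ne0$, then $y$ is not above $F$, and its stabilizer is trivial because the values $(\sigma\alpha)(y)$ are distinct.

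Suppose that $e(y)=0$. Then $h(y)=0$, so again $y$ is not above $F$. Some factor $\beta_\nu+\sigma\alpha$ lies in $e^2\OO_y$. Otherwise $e^2/(\beta_\nu+\sigma\alpha)$ would vanish at $y$ for every factor, and then so would $e^c/h$. If $\gamma$ fixes $y$, then $\beta_\nu+\gamma\sigma\alpha$ also lies in $e^2\OO_y$, and hence so does $\gamma\sigma\alpha-\sigma\alpha$. For $\gamma\ne1$ this difference divides $e$, which is impossible.
\end{proof}

\section{Galois Alterations with Isolated Ramification}
\label{Galois}

The essential assertion of the next theorem is (iii). The others are needed for the induction.

\begin{theorem}
\label{Alt}
Let $X$ be a model of $K$ of dimension $n\ge1$. Let $F\subset X$ be a finite set, $L_0/K$ a finite extension, and $\Phi\subset L_0^\times$ a finite set. There are a finite normal extension $L/K$ containing $L_0$, with group $G$, a normal $G$-model $S$ of $L$ dominating $X$, and a $G$-invariant ample toroidal divisor $D$ on $S$, such that:
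\begin{enumerate}
\item The elements of $\Phi$ are monomials.
\item There are monomials $\alpha_1,\dots,\alpha_n$ whose common stabilizer in $G$ is trivial, and such that each $\sigma\alpha_l-\tau\alpha_l$ $(\sigma,\tau\in G)$ is zero or a monomial.
\item There are a model $W$ of $L^G$, a morphism $\psi:S\to W$ inducing $L^G\subset L$, and a finite set $W_0\subset W$, such that $\psi$ is an \'etale $G$-covering above $W\setminus W_0$. Every point of $S$ above $F$ lies above $W_0$.
\item $|D|=\psi^{-1}|\Delta|$ for an ample effective Cartier divisor $\Delta\supset W_0$ on $W$.
\end{enumerate}
\end{theorem}

The idea is as follows. We fibre $X$ by curves and apply the theorem to the base. The fixed points then lie above a contractible subset $\Sigma$ of the base, but they may fill whole curves. Near $\Sigma$ we construct sections permuted freely by the Galois group of the base, and we separate them by a toroidal modification. These sections, together with a divisor pulled back from the base, form a divisor which misses the fixed points and is large enough to contract them.

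\begin{proof}
If $n=1$, let $L$ be a normal closure of $L_0$, let $S$ be its smooth model and let $W=S/G$. Choose $\alpha_1\ne0$ with trivial stabilizer. It suffices to take $D$ with large enough support, and $W_0=\psi(|D|)$.

Assume now that $n\ge2$ and that the theorem holds in dimension $m=n-1$.

\emph{Step $1$: reductions.}
Suppose that $L$ satisfies the conclusions, and let $q$ be a power of $p$. Then so does $L^{1/q}$: transport $S$ and $W$ by the Frobenius isomorphism $L^{1/q}\to L$, and note that a function is a monomial if its $q$-th power is one. We may therefore assume that $L_0/K$ is Galois, with group $\Gamma$.

Let $X_1$, $o$ and $Y$ be given by Proposition~\ref{Split}. Let $\alpha_n\ne0$ be a primitive element of $L_0/K$. Enlarge $\Phi$ so that it contains $\alpha_n$, the nonzero differences of its conjugates, and the ratios of the nonzero homogeneous coordinates on $Y$.

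\emph{Step $2$: the curve.}
Choose a separating transcendence basis $z_1,\dots,z_n$ of $K$, regular at $o$. Put $K'=k(z_1,\dots,z_m)$, and let $o'\in\PP^m$ be the image of $o$. For a large enough finite extension $L_0'/K'$, the field $L_0L_0'$ is the function field of a smooth, projective, geometrically connected curve $C$ over $L_0'$. The differential $dz_n$ is nonzero on $C$.

We choose a function $x=\ell/f\in K$, where $\ell$ and $f$ are sections of a very ample line bundle on $X_1$ and $\ell(o)\ne0$. We require the following on the geometric curve:
\begin{itemize}
\item $x$ has at least three poles, and its poles include all zeros and poles of $dz_n$ and of the elements of $\Phi$;
\item $dz_n/x$ is regular at the poles of $x$;
\item the zeros of $x$ are simple.
\end{itemize}
For this, take $f$ vanishing to high order at the images in $X_1$ of the required poles, and take $\ell$ general. The curve is generically unramified over its image in projective space, since $dz_n\ne0$. So the conditions on $\ell$ define a dense open set over $\overline{K'}$, and such a set has $k$-points.

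Mark the zeros and poles of $x$. The moduli stack of stable pointed curves is proper \cite{Knu} and has a finite covering by a projective scheme \cite[2.24]{dJ}. After enlarging $L_0'$, the marked points are therefore rational, and $C$ extends to a stable pointed curve over a model $B_0$ of $L_0'$. Over a dense open set $B_0^\circ$, this family is smooth, and the divisors of $x$, of $dz_n$ and of the elements of $\Phi$ are supported on the marked sections.

Let $\Phi'$ consist of the ratios of the nonzero homogeneous coordinates $y_i$ on $B_0$, together with $\varphi/y_0^{\deg\varphi}$, where $\varphi$ is a nonzero form vanishing on $B_0\setminus B_0^\circ$.

\emph{Step $3$: the base.}
Apply the theorem to $(\PP^m,\{o'\},L_0',\Phi')$. We obtain $L'$, its group $G'$, a $G'$-model $B$, functions $\alpha_1,\dots,\alpha_m$, and $\psi'$, $W'$, $W_0'$, $\Delta'$. We may take $\Delta'$ very ample. Put
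$$
\Sigma=\psi'^{-1}(W_0'),\qquad D_1=\psi'^*\Delta',
$$
and let $H$ be the pullback of a general divisor linearly equivalent to $\Delta'$. Then $H$ is nef, $\Sigma\subset|D_1|\setminus|H|$, and there is a $G'$-invariant function $u$ with
$$
\dv u=D_1-H .
$$
By Lemma~\ref{Tor}(iii), $D_1+H$ is toroidal. After an equivariant monomial blow-up, we may assume that $B$ dominates $B_0$ and that $4H$ and $D_1$ are comparable. We replace $\Sigma$ by its inverse image. It still contains the points above $o'$ and the points with nontrivial stabilizer in $G'$. By the choice of $\Phi'$, the set $B\setminus|D_1|$ maps into $B_0^\circ$.

Let $S_0\to B$ be the pullback of the stable curve. Its function field is $L=L_0L'$. This field is normal over $K$, and $G=\Aut(L/K)$ embeds in $\Gamma\times G'$. The group $G$ permutes the marked points of the generic fibre, because it fixes $x$. The scheme of isomorphisms between two stable pointed curves is finite over the base, and $B$ is normal. Hence $G$ acts on $S_0$.

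Let $Z$ be the sum of the sections which are zeros of $x$, let $Z_\infty$ be the sum of those which are poles, and put
$$
D_0=D_1+H+Z_\infty .
$$
By Lemma~\ref{Tor}(ii), both $D_0+Z$ and $D_0$ are toroidal. From now on the boundary is $D_0$, which does not contain $Z$. Conditions (i) and (ii) hold for $(S_0,D_0)$, and they persist under blowing up.

The line bundle $\omega_{S_0/B}(Z+Z_\infty)$ is relatively ample. The divisor of its rational section $dz_n/x$ has coefficient $0$ along $Z$ and positive coefficients along $Z_\infty$, and the rest of it lies above $|D_1|$. Add a large multiple of an ample effective divisor on $B$ with support $|D_1+H|$. This shows that $|D_0|$ is the support of an ample effective divisor.

Finally, replace $u$ by a power, and $D_1$ and $H$ by the corresponding multiples. We may then assume that
\begin{equation}
\label{Bounds}
\dv x\le Z+D_1,\qquad -D_1\le\dv\phi\le D_1,
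\end{equation}
whenever $\phi$ is some $\sigma\alpha_l$, or a nonzero difference $\sigma\alpha_l-\tau\alpha_l$, with $l\le m$.

\emph{Step $4$: separating an orbit of sections.}
Put $g=|G'|$, $a=g(3m+2)+1$ and $b=4a+3m$. For $\sigma\in G'$ define
$$
\lambda_\sigma=\sum_{l=1}^m u^{3l}\,\sigma\alpha_l,\qquad
\rho=aD_1-bH,\qquad
I_\sigma=(x-\lambda_\sigma)\OO_{S_0}+\OO_{S_0}(-\rho).
$$
The group $G$ permutes the ideals $I_\sigma$, and they are trivial outside $|D_0|$. By \eqref{Bounds},
\begin{equation}
\label{Pole}
\dv\lambda_\sigma\ge-3mH .
\end{equation}
Each point $y\in B$ is of one of the following two types.

\emph{Type} A: $4H\ge D_1$ near $y$. Then $\dv\lambda_\sigma\ge\rho$ near $y$, by \eqref{Pole}.

\emph{Type} B: $4H\le D_1$ near $y$, and $y\in|D_1|$. Then, near $y$,
\begin{equation}
\label{Small}
\dv\lambda_\sigma\ge\tfrac54D_1 ,
\end{equation}
and for $\sigma\ne\tau$,
\begin{equation}
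\label{Apart}
\lambda_\sigma-\lambda_\tau\ \text{ is a monomial, with }\ \dv(\lambda_\sigma-\lambda_\tau)\le(3m+1)D_1 .
\end{equation}
To see \eqref{Apart}, consider the first nonzero term of $\sum_lu^{3l}(\sigma\alpha_l-\tau\alpha_l)$. The quotient of any later nonzero term by this one has divisor at least $3(D_1-H)-2D_1\ge\frac14D_1$, so it vanishes at $y$. The sum is thus a unit times its first nonzero term.

Let $S_1$ be the blow-up of $S_0$ in the product of the ideals $I_\sigma+I_\tau$, over all pairs $(\sigma,\tau)$, including $\sigma=\tau$. We show that \emph{$D_0$ is toroidal on $S_1$}. Let $s_1\in S_1$ have images $s\in S_0$ and $y\in B$.

If $y$ is of type A, then near $s$ every $I_\sigma$ equals $x\OO+\OO(-\rho)$. The same is true if $y$ is of type B and $s\notin Z$, since $\lambda_\sigma/x$ then vanishes at $s$ by \eqref{Bounds} and \eqref{Small}. This ideal is monomial for $D_0+Z$, so Lemma~\ref{Tor}(i) applies.

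Suppose that $y$ is of type B and $s\in Z$. Choose a valuation $v$ of $L$ dominating $\OO_{s_1}$, and choose $\sigma$ with $v(x-\lambda_\sigma)$ maximal. Write $x=\mu\xi$, where $\xi$ is a local equation of $Z$ and $\mu$ is a monomial with $\dv\mu\le D_1$. By \eqref{Small}, $\lambda_\sigma/\mu$ vanishes on the fibre through $s$. So $\xi'=\xi-\lambda_\sigma/\mu$ is a coordinate on this fibre at $s$, and $D^*=D_0+\dv\xi'$ is toroidal near $s$.

The ideal $I_\sigma+I_\tau$ is generated by $x-\lambda_\sigma=\mu\xi'$, by $\lambda_\sigma-\lambda_\tau$ and by $\OO(-\rho)$. It is therefore monomial for $D^*$, by \eqref{Apart}. Let $S^*$ be the blow-up of $\prod_\tau(I_\sigma+I_\tau)$ near $s$. At the image of $s_1$ in $S^*$, the ideal $I_\sigma+I_\tau$ is invertible. It contains $I_\tau$, and by the choice of $\sigma$ the two ideals have the same value under $v$. Hence they are equal there. So all the $I_\tau$ are monomial for $D^*$ near that point, and near $s_1$ the variety $S_1$ is a monomial blow-up of $S^*$. Thus $D^*$ is toroidal near $s_1$, and so is $D_0$.

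Write $I_\sigma\OO_{S_1}=\OO(-P_\sigma)$, where $P_\sigma$ is a boundary divisor. After a further equivariant monomial blow-up, we may assume that $S_1$ dominates $Y$, hence also $X$ and $X_1$, and that each $P_\sigma$ is comparable with $(3m+2)D_1$.

\emph{Step $5$: locating the fixed points.}
Define two $G$-invariant divisors on $S_1$:
$$
H'=\sum_\sigma\bigl(\dv(x-\lambda_\sigma)-P_\sigma\bigr),\qquad
Q=\sum_\sigma P_\sigma-aD_1+gbH .
$$
The first is effective and the second is a boundary divisor. They satisfy
\begin{equation}
\label{Class}
H'+Q=(gb-a)H+\dv\Bigl(u^{-a}\prod_\sigma(x-\lambda_\sigma)\Bigr),
\end{equation}
where $gb-a>0$ and the function on the right is $G$-invariant. Call a point of $S_1$ \emph{bad} if it lies above $o$ or has a nontrivial stabilizer in $G$. The points above $F$ are bad.

\begin{claim*}
We have $Q\ge0$ near $|H'|$. Every bad point lies on $D_0$, and $Q$ has a negative coefficient along each component of $D_0$ through it.
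\end{claim*}

At a point of $H'$, some $x-\lambda_\sigma$ fails to generate $I_\sigma$. Then $P_\sigma=\rho$ and $\dv(x-\lambda_\sigma)\ge\rho$ near that point. With \eqref{Pole}, this gives $P_\tau\ge-bH$ for all $\tau$. So $\sum_\tau P_\tau\ge aD_1-gbH$, which is the first assertion.

For the second, note that if $s\in S_1$ is not above $o$, its stabilizer acts trivially on $L_0$, by Proposition~\ref{Split}. If $s$ is not above $\Sigma$, then it is not above $o'$, hence not above $o$, and its stabilizer also acts trivially on $L'$. So a bad point $s$ lies above $\Sigma$. In particular $s\in|D_1|\setminus|H|$, and its image in $B$ is of type B.

Suppose that $P_\sigma\ge(3m+2)D_1$ near $s$ for some $\sigma$. Then $x=(x-\lambda_\sigma)+\lambda_\sigma$ vanishes at $s$, and so does $\ell=xf$. Since $\ell(o)\ne0$, the point $s$ is not above $o$. If $\gamma\in G$ fixes $s$, then $x-\lambda_\sigma$ and $x-\lambda_{\gamma\sigma}$ both have divisor at least $(3m+2)D_1$ near $s$. By \eqref{Apart}, $\gamma$ acts trivially on $L'$. It also acts trivially on $L_0$, so $\gamma=1$. This contradicts the assumption that $s$ is bad.

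By comparability, $P_\sigma\le(3m+2)D_1$ near $s$ for every $\sigma$. Hence $Q\le-D_1$ near $s$. Our blow-ups are isomorphisms above $B\setminus|D_1+H|$, so the only other components of $D_0$ through $s$ are strict transforms of components of $Z_\infty$. Along these, each $P_\sigma$ has the same negative coefficient as $\dv x$. The claim is proved.

\emph{Step $6$: the contraction.}
Let $D'$ be an invariant ample effective divisor on $S_1$ with support $|D_0|$. For $N$ large, the claim still holds with $Q'=D'+NQ$ in place of $Q$. Put
$$
A=Q'+NH',\qquad A'=D'+N(gb-a)H .
$$
By \eqref{Class}, $A-A'$ is the divisor of an invariant function. Since $H$ is nef, $A$ and $A'$ are ample.

Let $t$ be the rational section of $\OO(A)$ with divisor $A$. Let $S$ be the normalized closure of its graph in the $\PP^1$-bundle, that is, the blow-up of $\OO+\OO(-A)$. This ideal equals the monomial ideal $\OO+\OO(-Q')$: both are trivial near $|H'|$, by the claim, and $A=Q'$ elsewhere. So $D_0$ is toroidal on $S$. We take for $D$ an invariant ample effective divisor on $S$ with support $|D_0|$.

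Let $E$ be the pullback to $S$ of the section at infinity. It is an effective boundary divisor. Near a bad point, $-A=-Q'$ is an effective divisor passing through that point. Hence every point of $S$ above a bad point lies on $E$.

Let $\widetilde W$ be the normalization of $(S_1)_t$. The equivariant morphism $S\to\widetilde W$ sends $E$ onto the finite set above the vertex, and is an isomorphism elsewhere. Put $W=\widetilde W/G$, and let $W_0$ be the image of $E$. Since $G$ acts freely on $S\setminus|E|$, condition (iii) holds.

The divisor $A+E$ is the pullback of the ample $\QQ$-Cartier divisor $\{w=0\}$ of the cone. So $A'+E$ is the pullback of an invariant, ample, effective $\QQ$-Cartier divisor on $\widetilde W$. A multiple of that divisor descends to a Cartier divisor $\Delta$ on $W$. As $|A'+E|=|D|\supset|E|$, condition (iv) holds.
\end{proof}

\section{Purely Inseparable Descent}
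\label{Insep}

\begin{theorem}
\label{Descent}
Let $\Omega/K$ be a finite purely inseparable extension of function fields of dimension $n$. If $\Omega$ has an almost smooth model $(Y,U)$, then $K$ has an almost smooth model $(Y',U')$. If $X$ is a model of $K$ and the rational map $U\to X$ is a morphism, then $U'\to X$ may be taken to be a morphism.
\end{theorem}

It suffices to treat the case $[\Omega:K]=p$, and we assume this for the rest of the section. The $K$-derivations of $\Omega$ then form an $\Omega$-vector space of dimension one, stable under $p$-th powers. On a smooth variety $U$ with function field $\Omega$, the regular ones form a reflexive sheaf of rank one, hence an invertible sheaf. If $\partial$ is a local generator, let $J=J_U$ be the ideal generated by $\partial(\OO_U)$. The following lemma is classical.

\begin{lemma}
\label{Regular}
Suppose that some $K$-derivation $\delta$ is regular and nonzero at $y\in U$. Then the ring $\OO_y\cap K$ is regular, and the differentials at $y$ of its elements span a space of dimension $n-1$.
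\end{lemma}

\begin{proof}
After multiplying $\delta$ by a unit, we have $\delta t=1$ for some $t$ vanishing at $y$. Since $\delta^p$ is a multiple of $\delta$ and kills $t$, it is zero. The operator $\phi\mapsto\sum_{i<p}(-t)^i\delta^i\phi/i!$ then maps $\OO_y$ into $\OO_y\cap K$, and it is the identity modulo $t$. This gives the second assertion. The ring $\OO_y$ is free over $\OO_y\cap K$ with basis $1,t,\dots,t^{p-1}$, and the first assertion follows by flat descent.
\end{proof}

So we have to make $V(J)$ finite. We do this by dilatations along hypersurfaces whose equations are nearly constant for the derivation.

We write almost smooth models in the form $Y=\Proj R$. Here $R$ is a finitely generated graded domain, and $U$ is covered by the open sets $\{z\ne0\}$ with $z\in R_1$. On such an open set we identify $h\in R_N$ with $h/z^N$. If $p\mid N$, a change of $z$ multiplies this function by the $p$-th power of a unit.

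Let $\RR\subset\OO_U$ be a quasi-coherent $\OO_U^p$-subalgebra. Its \emph{rank} at $y$ is the dimension of the space spanned by the differentials at $y$ of its sections. For $p\mid N$, let $V\subset R_N$ be the vector space of forms which lie in $\RR$ on $U$. It contains the $p$-th powers of the forms of degree $N/p$. We fix $N$ large and divisible. Then $V$ has no base point on $Y$, and it generates $\RR$ as an $\OO_U^p$-module. To see the latter, take generators on a finite affine covering of $U$ and clear denominators with $p$-th powers.

We use the following dimension count repeatedly. Suppose that at each point of a scheme $\Gamma$ of finite type, an algebraic condition imposes at least $c$ independent linear conditions on $h\in V$. Then for general $h$, the condition holds on a set of dimension at most $\dim\Gamma-c$. A set of negative dimension is empty.

\begin{lemma}
\label{Dilate}
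Let $e\in R$ be the $p$-th power of a nonzero form, with $\deg e<N$. Assume that for every $r$, the points of $U\cap\{e=0\}$ where $\RR$ has rank at most $r$ form a set of dimension at most $r$. Let $h\in V$ be general, put $w=h/e$, and let $U^+$ be the part of $Y^+=\Proj R[w]$ above $U$. Then $(Y^+,U^+)$ is an almost smooth model. Locally over $U$, the variety $U^+$ is the hypersurface $ew=h$ in $U\times\Aff^1$.
\end{lemma}

\begin{proof}
Since $V$ generates $\RR$ over $\OO_U^p$, the $1$-jet at $y$ of any section of $\RR$ is the $1$-jet of an element of $V$. So if the rank at $y$ is $r$, the equations $h(y)=0$ and $dh(y)=0$ impose $r+1$ conditions. By the hypothesis, a general $h$ satisfies them at no point of $U\cap\{e=0\}$.

As $d(ew-h)=e\,dw-dh$, the hypersurface $ew=h$ is smooth. None of its components lies in $\{e=0\}$, so it is $U^+$. A general $h$ has no zero on the finite set $Y\setminus U$. A point of $Y^+$ above this set therefore satisfies $e\ne0$, and there $Y^+$ is isomorphic to $Y$. The remaining locus in $Y^+$, where all elements of $R$ of positive degree vanish, has at most one point.
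\end{proof}

\begin{proposition}
\label{Drop}
Let $(Y,U)$ be an almost smooth model of $\Omega$ with $\dim V(J_U)\le n-j$, where $1\le j\le n-1$. There is an almost smooth model $(Y^+,U^+)$ of $\Omega$, with a birational morphism $U^+\to U$, such that $\dim V(J_{U^+})\le n-j-1$.
\end{proposition}

\begin{proof}
Write $J=J_U$. Choose a nonzero form $e_0$ of positive degree which lies in $J^j$ on $U$. Put
$$
e'=e_0^{\,p},\qquad e=e'^2,\qquad \delta=e\partial ,
$$
where $\partial$ is a local generator on $U$. We apply Lemma~\ref{Dilate} $j$ times with $e$, and then once with $e'$.

\emph{Step $1$: the inductive statement.}
We construct almost smooth models $(Y_l,U_l)$ for $0\le l\le j$, starting from $U_0=U$. Locally over $U$, the variety $U_l$ will be closed in $U\times\Aff^l$, with coordinates $w_1,\dots,w_l$. Putting $a_i=\delta w_i$, we require:
\begin{itemize}
\item[(a)] $a_i\in J\OO_{U_l}$ and $\delta a_i\in e\OO_{U_l}$ for $i\le l$. In particular $\delta$ is regular on $U_l$.
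\item[(b)] The set $\Sigma_l=V(J\OO_{U_l})$ has dimension at most $n-j$.
\item[(c)] Let $\widetilde U_l$ be the ordinary, unnormalized blow-up of $J\OO_{U_l}$, and let $\iota$ be a local generator of $J$ on it. Then
$$
\Gamma_l=\{e=a_1/\iota=\dots=a_l/\iota=0\}\subset\widetilde U_l
$$
has dimension at most $n-l-1$.
\end{itemize}
These conditions hold for $l=0$.

Assume that they hold for some $l\le j$. Since $e\in J$, the zero locus of $\delta$ on $U_l$ is
$$
Z_l=\{e=a_1=\dots=a_l=0\}.
$$
It is contained in the union of $\Sigma_l$ and the image of $\Gamma_l$. Hence $\dim Z_l\le n-l$.

Let $\RR_l\subset\OO_{U_l}$ be the subalgebra generated by $\OO_U$ and $\OO_{U_l}\cap K$. Then
\begin{equation}
\label{Stable}
\partial\RR_l\subset J\RR_l\subset\RR_l .
\end{equation}
The cotangent spaces of $U_l$ are spanned by $d\OO_U$ and $dw_1,\dots,dw_l$, so $\RR_l$ has rank at least $n-l$ everywhere. Outside $Z_l$ its rank is at least $n-1$, by Lemma~\ref{Regular}. Since $\dim Z_l\le n-l$ and $\dim\{e=0\}\le n-1$, the algebra $\RR_l$ satisfies the hypothesis of Lemma~\ref{Dilate}. So does any larger algebra.

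\emph{Step $2$: passing from $l<j$ to $l+1$.}
Apply Lemma~\ref{Dilate} to $\RR_l$ and $e$, and call the new coordinate $w_{l+1}=h/e$. Then $a_{l+1}=\partial h$, and (a) follows from \eqref{Stable}. Locally $\Sigma_{l+1}=(\Sigma_l\cap\{h=0\})\times\Aff^1$, which gives (b).

The variety $\widetilde U_{l+1}$ is locally a closed subvariety of $\widetilde U_l\times\Aff^1$, and
$$
\Gamma_{l+1}\subset\bigl(\Gamma_l\cap\{h=\partial h/\iota=0\}\bigr)\times\Aff^1 .
$$
The functions $\partial h$, for $h\in V$, generate $J\OO_{U_l}$, because $\RR_l$ contains $\OO_U$. Also, $V$ contains $p$-th powers which do not vanish at a given point. So the equations $h=\partial h/\iota=0$ impose two conditions at each point of $\Gamma_l$. Thus $\dim\Gamma_{l+1}\le(n-l-1)-2+1$, which is (c).

\emph{Step $3$: the last dilatation.}
On $U_j$, consider the algebra
$$
\RR=\{\phi\in\OO_{U_j}\mid\delta\phi\in e'\OO_{U_j}\}.
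$$
It contains $\RR_j$, by \eqref{Stable}. Let $\Gamma\subset U_j$ be the image of $\Gamma_j$. It is closed, of dimension at most $n-j-1$. We claim that for each $y\in Z_j\setminus\Gamma$, there is $\phi\in\RR_y$ such that $\delta\phi/e'$ is a unit at $y$.

The ideal $I=(a_1,\dots,a_j)$ of $\OO_y$ generates $J$ at every point of $\widetilde U_j$ above $y$. So $J\OO_y$ is integral over $I$. The Brian\c{c}on--Skoda Theorem \cite{LS} states that if an ideal $I$ of a regular local ring has $j$ generators, then the integral closure of $I^j$ lies in $I$. Hence $J^j\OO_y\subset I$, and we can write $e_0=\sum b_ia_i$ with $b_i\in\OO_y$. Put
$$
\phi=\sum_{i=1}^j b_i^{\,p}\,a_i^{\,p-1}\,w_i .
$$
By (a), $\delta\phi\equiv\sum b_i^{\,p}a_i^{\,p}=e'$ modulo $e=e'^2$. As $e'(y)=0$, this proves the claim.

Apply Lemma~\ref{Dilate} to $\RR$ and $e'$. We obtain $(Y^+,U^+)$, with new coordinate $w=h/e'$. Since $\delta w=\delta h/e'$ is regular, $\delta$ is regular on $U^+$. Its zero locus contains $V(J_{U^+})$, and is locally contained in
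$$
\bigl(Z_j\cap\{h=\delta h/e'=0\}\bigr)\times\Aff^1 .
$$
By the claim, the two equations impose two conditions on $h$ at each point of $Z_j\setminus\Gamma$. They impose at least one at each point of $\Gamma$. So the displayed set has dimension at most
$$
\max\bigl((n-j)-2,\ (n-j-1)-1\bigr)+1=n-j-1 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Descent}]
Apply Proposition~\ref{Drop} for $j=1,\dots,n-1$, and normalize. We may thus assume that $V(J_U)$ is finite and that $Y$ is normal. Let $Y'$ be the topological space $Y$ with the structure sheaf $\OO_Y\cap K$. It is finite over $(Y,\OO_Y^p)$, so it is a model of $K$. By Lemma~\ref{Regular}, it is smooth on $U'=U\setminus V(J_U)$. A morphism $U\to X$ inducing $K\subset\Omega$ gives a morphism $U'\to X$.
\end{proof}

\section{Models with One Singular Point}
\label{OnePoint}

\begin{proof}[Proof of the Main Theorem]
We may assume that $n=\dim X\ge2$. Apply Theorem~\ref{Alt} with $L_0=K=k(X)$ and with $F$ and $\Phi$ empty. The variety $W\setminus W_0$ is an \'etale quotient of an open subset of $S$. It is therefore locally toric, and it maps to $X$. By Proposition~\ref{ToricToSmooth}, the field $L^G$ has an almost smooth model whose smooth part maps to $X$. Since $L^G/K$ is purely inseparable, Theorem~\ref{Descent} gives an almost smooth model $(Y_0,U)$ of $K$ with a morphism $U\to X$. We may take $Y_0$ normal.

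It remains to pass from finitely many points to one. Choose a very ample $\LL$ on $Y_0$ with a nonzero section vanishing on $Y_0\setminus U$, and let $e$ be the $p$-th power of this section. Let $h$ be a general section of $\LL^{p+1}$. The closure $\widehat Y$ of the graph of $h/e$ in the $\PP^1$-bundle compactifying $\LL$ has the equation $ew_1=hw_0$.

Near $Y_0\setminus U$ we have $h\ne0$, so $\widehat Y$ is isomorphic to $Y_0$ there. Above $U$, it is a hypersurface in a smooth variety, and it is singular only along $\{e=h=w_0=0\}$, which has codimension $2$. Hence $\widehat Y$ is normal. It meets the section at infinity in a copy of the ample divisor $\{e=0\}$, which is connected. So the normalization $Y$ of $(Y_0)_{h/e}$ has a single point $y$ above the vertex. The complement of $y$ is $\widehat Y\cap\{w_0\ne0\}$, which is smooth and maps to $U$.
\end{proof}

\begin{corollary}
Every function field $K$ of dimension $n\ge2$ over $k$ contains an element $t$ such that $K$ is the function field of a smooth projective variety over $k(t)$.
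\end{corollary}

\begin{proof}
Take a general pencil of hyperplane sections of $Y$ and blow up its base locus. By Bertini's Theorem, the general fibre of the resulting morphism to $\PP^1$ is smooth.
\end{proof}

\section{Varieties over Finite Fields}
\label{Finite}

In this section $X$ is a geometrically integral variety of dimension $n\ge2$ over a finite field $k_0$, and $\ell$ is a prime different from $p$.

\begin{corollary}
There are a finite extension $\FF_q$ of $k_0$ and a normal projective variety $Y$ over $\FF_q$, birational to $X\otimes\FF_q$, with at most one singular geometric point. Moreover:
\begin{enumerate}
\item $X\otimes\FF_q$ satisfies $(\mathbf{RS2})$.
\item For $i>n$, the space $H^i(\bar Y,\QQ_\ell)$ is pure of weight $i$. The characteristic polynomial of the geometric Frobenius $\mathrm{Fr}$ on it has integer coefficients, independent of $\ell$.
\item As $s\to\infty$,
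$$
|Y(\FF_{q^s})|=\sum_{i=n+1}^{2n}(-1)^i\Tr\bigl(\mathrm{Fr}^s\mid H^i(\bar Y,\QQ_\ell)\bigr)+O(q^{sn/2}).
$$
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the Main Theorem to a projective model of $X\otimes\bar k_0$. The resulting variety and birational map are defined over a finite extension of $k_0$. This gives $Y$, and it gives (i) for $n\ge3$. For $n=2$, assertion (i) is resolution for surfaces.

Purity in (ii) is \cite[Prop.~8.7(i)]{GL}, applied to a singular locus of dimension at most $0$. By Deligne's theorem \cite{Del}, the weights on $H^i$ are at most $n$ when $i\le n$. Hence, for $i>n$, the eigenvalues on $H^i$ are exactly the reciprocal zeros or poles of weight $i$ of the zeta function of $Y$. This proves (ii), and (iii) follows from the trace formula.
\end{proof}

\end{document}
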